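\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\blacksquare$\bigbreak}
\newcommand{\step}[2]{\medskip\noindent(#1) {\em #2}\medskip}
\def\LL{,\ldots,}

\title{Blockades and the ordered Ramsey numbers of matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an ordered graph $H$, let $r(H;q)$ be the least $N$ such that every $q$-colouring of the edges of the ordered complete graph
on $N$ vertices has a monochromatic copy of $H$, with its vertices in the right order. How large can this be when $H$ is a matching
with $n$ vertices? Conlon, Fox, Lee and Sudakov showed that for two colours the answer lies between
$n^{\Omega(\log n/\log\log n)}$ and $n^{O(\log n)}$. They asked for this gap to be closed, and they proposed that $n^{O(\log n)}$
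is an upper bound for every fixed number of colours.

We settle both problems. For each fixed $q\ge 2$, the maximum of $\log r(M;q)$ over all ordered matchings $M$ with $n$ vertices has order
$(\log n)^q/(\log\log n)^{q-2}$, and almost all matchings attain this order. Thus the answer for two colours is $n^{\Theta(\log n)}$,
and the proposed bound is false for every $q\ge 3$.

We also show that $\log r(H;q)=O((\log n)^q)$ for all $n$-vertex ordered graphs $H$ of bounded degeneracy, where the exponent $q$ is best possible,
and we deduce new bounds on monochromatic sparse digraphs in edge-coloured tournaments.
\end{abstract}

\section{Introduction}

An {\em ordered graph} is a finite simple graph whose vertex set is linearly ordered. A {\em copy} of an ordered graph $H$ is a subgraph,
not necessarily induced, that is isomorphic to $H$ by an order-preserving map. The {\em ordered Ramsey number} $r(H;q)$ is the least $N$ such that,
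however the edges of the ordered complete graph $K_N$ are coloured with $q$ colours, there is a monochromatic copy of $H$.
By an {\em ordered matching} we mean an ordered graph in which all degrees are one. Logarithms are to base two.

Unordered matchings have linear Ramsey numbers, but ordered matchings behave quite differently. Conlon, Fox, Lee and
Sudakov~\cite{cfls} proved the following; the lower bound was found independently by Balko, Cibulka, Kr\'al and Kyn\v{c}l~\cite{bckk}.

\begin{thm}\label{known}
Every ordered matching $M$ with $n$ vertices satisfies $r(M;2)\le n^{\lceil\log n\rceil}$, and $r(M;q)\le n^{(2\log n)^{q-1}}$ for $q\ge 3$.
There exists $c>0$ such that for arbitrarily large $n$, some such $M$ satisfies $r(M;2)\ge n^{c\log n/\log\log n}$.
\end{thm}

Two of the problems posed in~\cite{cfls} concern these bounds (see also the survey~\cite{survey}). One is to close the gap for two colours.
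The other is to show that extra colours make little difference:

\begin{thm}\label{problem}
{\bf Problem:} Show that for every $q\ge 3$ there exists $C$ such that $r(M;q)\le n^{C\log n}$ for every ordered matching $M$ with $n$ vertices.
\end{thm}

To our knowledge, the orders of magnitude in the exponents of \ref{known} have not been improved since. Our main result answers both problems.
Define
$$f_q(n)=\frac{(\log n)^q}{(\log\log n)^{q-2}}.$$

\begin{thm}\label{main}
For every integer $q\ge 2$ there exist $c,C>0$ such that, for all sufficiently large even $n$:
\begin{itemize}
\item every ordered matching $M$ with $n$ vertices satisfies $\log r(M;q)\le Cf_q(n)$; and
\item all but an $o(1)$ fraction of the ordered matchings $M$ with $n$ vertices satisfy $\log r(M;q)\ge cf_q(n)$.
\end{itemize}
\end{thm}

So for two colours it is the upper bound of \ref{known} that has the right form. For each $q\ge 3$, the statement in \ref{problem} is false, and
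the upper bound of \ref{known} is not sharp either: its exponent is too large by a factor of order $(\log\log n)^{q-2}$.

The two-colour construction gives a little more. The {\em interval chromatic number} of an ordered graph is the least number of intervals, each a stable set,
into which its vertex set can be partitioned. A graph is {\em $d$-degenerate} if each of its non-null subgraphs has a vertex of degree at most $d$.
It is shown in~\cite{cfls} that $r(H;2)\le n^{O(d\log k)}$ when $H$ is $d$-degenerate and has $n$ vertices and interval chromatic number $k\ge 2$.
Gishboliner and Li~\cite{gl} recently asked for the best exponent, as a function of $k$, when $H$ is a forest. The next result shows that it is
$\Theta(\log k)$.

\begin{thm}\label{chi}
For all integers $k\ge 128$ and $n\ge k^{50}$, there is an ordered matching $M$, with at most $n$ vertices and interval chromatic number at most $k$,
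such that $r(M;2)\ge n^{(\log k)/154}$.
\end{thm}

What about more colours, for sparse graphs other than matchings? Fox, He and Wigderson~\cite{fhw} bounded $\log r(H;q)$ by a power of $\log n$ when $H$ has bounded degree,
but their power grows exponentially with $q$. We reduce it to $q$, which is best possible by \ref{main}.

\begin{thm}\label{degen}
For all integers $d,q\ge 1$ there exists $C$ such that $\log r(H;q)\le C(\log n)^q$ for every $d$-degenerate ordered graph $H$ with $n\ge 2$ vertices.
\end{thm}

These results have consequences for tournaments. For an acyclic digraph $D$, let $\vec r(D;q)$ be the least $N$ such that every $N$-vertex tournament with $q$-coloured
edges has a monochromatic subdigraph isomorphic to $D$. For $q\ge 2$ and $n$-vertex digraphs of bounded degree, it is shown in~\cite{fhw} that
$\log \vec r(D;q)$ can be $\Omega((\log n)^2/\log\log n)$, and is at most a power of $\log n$ that again grows exponentially with $q$. We show that the
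right power is linear in $q$.

\begin{thm}\label{tour}
For all integers $q\ge 2$ and $d\ge 1$ there exist $c,C>0$ such that, for all sufficiently large even $n$:
\begin{itemize}
\item every $n$-vertex acyclic digraph $D$ with $d$-degenerate underlying graph satisfies $\log \vec r(D;q)\le C(\log n)^{2q}$; and
\item some $n$-vertex acyclic digraph $D$ with maximum degree at most three satisfies $\log \vec r(D;q)\ge cf_q(n)$.
\end{itemize}
\end{thm}

Our approach has some resemblance to work of Chudnovsky, Scott, Seymour and Spirkl~\cite{pure10} on pure pairs in tournaments. They study an ordered pattern by means of a
blockade that respects the order, and reduce questions about a disconnected pattern to questions about its components and about anticomplete pairs.
In their final section they construct examples by starting from a random graph that is sparse on small sets and yet has an edge between every two large sets
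(following Erd\H{o}s~\cite{erdos}), and then treating the pairs of vertices one scale at a time, from the coarsest to the finest. Both ideas have analogues here, although we need none of the theorems of~\cite{pure10}.

The lower bound of \ref{known} comes from a lexicographic power of a random colouring, in which the colour between two blocks is fixed as soon as they separate. That permits
monochromatic cliques of logarithmic size at each scale, and this is the source of the factor $\log\log n$. We fix only a locally sparse random set of pairs at each scale,
and leave the others to finer scales. Each scale then contributes only a constant factor. (Random structures attached to the levels of a tree have also been used for hypergraph Ramsey numbers,
for instance in~\cite{hyper}.)

Here is a guide to the proofs.
\begin{itemize}
\item Section \ref{sec:minors} turns \ref{main} into a statement about blockades.
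\item Section \ref{sec:scales} contains the main construction and the proof of \ref{chi}, and section \ref{sec:more} extends the construction to more colours.
\item Section \ref{sec:upper} gives the upper bound that completes the proof of \ref{main}.
\item Sections \ref{sec:degen} and \ref{sec:tour} contain the proofs of \ref{degen} and \ref{tour}.
\end{itemize}

\section{Blockades and interval minors}\label{sec:minors}

If $X,Y$ are subsets of an ordered set, $X<Y$ means that every member of $X$ precedes every member of $Y$. For us, a {\em blockade} is a sequence of nonempty
sets $B_1<\cdots<B_s$, called {\em blocks}. (These are the ``respectful'' blockades of~\cite{pure10}.) Its {\em length} is $s$, and its {\em width} is the size of its smallest block.
Intervals are always nonempty.

For an ordered graph $G$, let $\mu(G)$ be the greatest length of a blockade in $V(G)$ with an edge of $G$ between every two blocks. Each block can be enlarged to the interval
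that it spans, so we may take the blocks to be intervals when convenient. Thus $\mu(G)$ is the size of the largest complete {\em interval minor} of $G$, a notion that goes back to Fox~\cite{fox}.
Let $R_q(s)$ be the least $N$ such that in every $q$-colouring of the edges of the ordered graph $K_N$, the graph $G$ formed by some colour satisfies $\mu(G)\ge s$.
The case $q=2$ was considered by Bourneuf, Cocquet, Tang and Thomass\'e~\cite{bctt}, whose bounds leave the same gap as \ref{known}. We will prove:

\begin{thm}\label{minors}
For each fixed $q\ge 2$, $\log R_q(s)=\Theta(f_q(s))$ as $s\to\infty$.
\end{thm}

To pass from this to matchings we need two observations, both implicit in~\cite{cfls}.

\begin{thm}\label{translate}
If $M$ is an ordered matching with $n$ vertices, then $R_q(\mu(M))\le r(M;q)\le R_q(n)$.
\end{thm}
\Proof
If $G$ has a copy of $M$ then $\mu(G)\ge \mu(M)$, and the first inequality follows. For the second, let $V(M)=\{1\LL n\}$, and let $(B_1\LL B_n)$ be a blockade with an edge of $G$
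between every two blocks. For each edge $ij$ of $M$, pick an edge of $G$ between $B_i$ and $B_j$. Exactly one vertex is picked from each block, and so these edges
form a copy of $M$. Hence \ref{translate} holds.~\bbox

\begin{thm}\label{randommatch}
Let $M$ be a uniformly random ordered matching with $n$ vertices. Then $\mu(M)\ge \lfloor n^{1/3}\rfloor$ with probability $1-o(1)$.
\end{thm}
\Proof
Take $\lfloor n^{1/3}\rfloor$ disjoint intervals of size $w=\lfloor n^{2/3}\rfloor$, and let $I,J$ be two of them. Reveal the partners of the vertices of $I$ one at a time.
This takes at least $w/2$ steps, and while no partner has been found in $J$, the next is in $J$ with probability at least $w/n$. So the probability that there is no edge between
$I$ and $J$ is at most $e^{-w^2/(2n)}$. Summing over all pairs $I,J$ gives \ref{randommatch}.~\bbox

Since $f_q(\lfloor n^{1/3}\rfloor)=\Theta(f_q(n))$, these three statements imply \ref{main}. It remains to prove \ref{minors}.

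\section{Deciding pairs one scale at a time}\label{sec:scales}

A {\em word} is a finite sequence of letters from an ordered alphabet. Words of equal length are ordered lexicographically, and $|u|$ denotes the length of a word $u$.
The {\em root} of an interval of words is the longest common prefix of its members.

Throughout this section, $q\ge 2$, $m\ge 1$ and $A\ge \max(2^{30m},q^{10})$ are integers. The alphabet is $\{1\LL A\}$, the colours are $1\LL q$, and
$$b=32^m+1\le 2^{6m}.$$
A {\em fork} of length $j$, where $1\le j\le m$, is an unordered pair of words of length $j$ with different first letters. Its {\em truncations} are the forks obtained by
keeping only the first $i$ letters of both words, for $1\le i\le j$. A {\em marking} gives a colour, called a {\em mark}, to some of the forks. A fork is {\em fresh} if none of
its strictly shorter truncations is marked.

We want a marking that is sparse on small sets, but in which every colour occurs wherever there are many fresh forks.

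\begin{thm}\label{marking}
There is a marking with the following two properties, for $1\le j\le m$.
\begin{itemize}
\item If $X$ is a set of words of length $j$ and $1\le |X|\le b$, then fewer than $4j|X|$ marked forks lie within $X$.
\item If $Y,Z$ are disjoint sets of words of length $j$, and $c$ is a colour, and no fresh fork between $Y$ and $Z$ has mark $c$, then there are at most $A^2(|Y|+|Z|)$ fresh forks
between $Y$ and $Z$.
\end{itemize}
\end{thm}
\Proof
Independently for each fork, give it each of the $q$ marks with probability $1/A$, and no mark with probability $1-q/A$.

For $h\le b$ we have $h^2q\le A^{2/5}A^{1/10}=A^{1/2}$. Consequently the probability that the first property fails, for some $j$ and some set of size $h$, is at most
$$\sum_{j=1}^m\sum_{h=1}^b A^{jh}(h^2q/A)^{4jh}\le \sum_{j,h\ge 1}A^{-jh}\le 4/A.$$

For the second, fix $j$ and $c$, and condition on the marks of all forks of length less than $j$. This determines which forks of length $j$ are fresh.
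There are at most $(2A^m)^h\le A^{2mh}$ choices of $(Y,Z)$ with $|Y|+|Z|=h$. If there are more than $A^2h$ fresh forks between $Y$ and $Z$, the probability that none has mark $c$
is at most $e^{-Ah}\le A^{-3mh}$, since $3m\log A\le (\log A)^2\le A$. So the second property fails with probability at most
$qm\sum_{h\ge 1}A^{-mh}\le 2qm/A$. Since $4+2qm<A$, \ref{marking} follows.~\bbox

Fix such a marking. Let $x,y$ be distinct words of the same length, at most $m$. Deleting their longest common prefix leaves a fork. We call the pair $\{x,y\}$ {\em decided} if some
truncation of this fork is marked, and in that case its {\em colour} is the mark of the shortest marked truncation. If $\{x,y\}$ is decided with colour $c$, then so is every pair
obtained by extending $x$ and $y$ to a common length at most $m$.

The next statement is the heart of the construction. It says that a set of pairwise decided words gains only a constant factor at each scale, however large the alphabet is.
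The choice of $u$ in its proof is a discrete form of the Frostman condition from geometric measure theory.

\begin{thm}\label{clique}
There do not exist $b$ distinct words of the same length $i\le m$, every two of which form a decided pair.
\end{thm}
\Proof
Suppose that $X$ is a set of $b$ such words. For each word $u$ with $|u|\le i$, let $X_u$ be the set of members of $X$ with prefix $u$, and choose $u$ with $32^{|u|}|X_u|$ maximum.
This quantity equals $b$ for the empty word, and is at most $32^m<b$ for words of length $i$; so $|u|<i$.

Choose two members $ux,uy$ of $X_u$, uniformly and independently. For $1\le j\le i-|u|$, let $x^j,y^j$ be the prefixes of $x,y$ of length $j$. By the choice of $u$, each of
$x^j,y^j$ takes any given value with probability at most $32^{-j}$.

\step{1}{For each $j$, the probability that $\{x^j,y^j\}$ is a marked fork is at most $16j\cdot 32^{-j}$.}

\noindent
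There are at most $b$ possible values of $x^j$. Consider the graph on these values whose edges are the marked forks. By the first property of \ref{marking}, each of its non-null subgraphs has a
vertex of degree less than $8j$, and so it has an orientation with all outdegrees less than $8j$. Given $x^j$, the probability that $y^j$ is one of its out-neighbours is at most
$8j\cdot 32^{-j}$, and the same holds with $x,y$ exchanged. So (1) holds.

\medskip

If $x^1\ne y^1$, then since $\{ux,uy\}$ is decided, $\{x^j,y^j\}$ is a marked fork for some $j$. Also, $x^1=y^1$ with probability at most $1/32$. Hence
$$1\le \frac1{32}+\sum_{j\ge 1}16j\cdot 32^{-j}=\frac1{32}+\frac{512}{961},$$
which is false. This contradiction establishes \ref{clique}.~\bbox

On the other hand, between two large sets that avoid some colour, almost all pairs are decided.

\begin{thm}\label{undecided}
Let $Y,Z$ be disjoint sets of words of length $i\le m$, and let $c$ be a colour. If no pair between $Y$ and $Z$ is decided with colour $c$, then at most $mA^2(|Y|+|Z|)$ pairs between
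$Y$ and $Z$ are undecided.
\end{thm}
\Proof
For each word $u$ with $|u|<i$, let $Y(u)=\{y:uy\in Y\}$, and define $Z(u)$ similarly. These two sets are disjoint. No fresh fork $\{y,z\}$ between them has mark $c$, because otherwise
$\{uy,uz\}$ would be decided with colour $c$. So by \ref{marking} there are at most $A^2(|Y(u)|+|Z(u)|)$ fresh forks between them. Each undecided pair between $Y$ and $Z$ with longest common prefix $u$
yields a different one of these forks. Since $\sum_u(|Y(u)|+|Z(u)|)=i(|Y|+|Z|)$, summing over $u$ gives \ref{undecided}.~\bbox

Combining the last two statements, we obtain:

\begin{thm}\label{base}
There is a $q$-colouring of the edges of the ordered complete graph with $A^m$ vertices, with the following property. Suppose that $2^{7m}A^4$ pairwise disjoint intervals are divided into
$2^{7m}$ classes of size $A^4$. Then for every colour $c$, there are two intervals in different classes such that all edges between them have colour $c$.
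\end{thm}
\Proof
The vertices are the words of length $m$. Give each decided pair its colour, and colour the other pairs arbitrarily. Let intervals, classes and a colour $c$ be given, and put $w=mb^2A^2$.

\step{1}{There exist $i\le m$, and $b$ different classes $\mathcal I_1\LL \mathcal I_b$, and pairwise disjoint sets $X_1\LL X_b$, such that each $X_a$ consists of $w$ words of length $i$
that are roots of intervals in $\mathcal I_a$.}

\noindent
An interval with root $u$, where $|u|<m$, contains two consecutive vertices whose longest common prefix is $u$, and there are only $A-1$ such pairs of vertices. An interval with a root of length $m$ is a single vertex.
So no word is the root of more than $A$ of our intervals. Hence for each class there exists $i\in\{0\LL m\}$ such that its intervals have at least $A^3/(m+1)$ different roots of length $i$.
Now $A^3/(m+1)\ge bw$, because $m(m+1)b^3\le 2^{20m}\le A$. Since $2^{7m}\ge (m+1)b$, some $b$ classes share the same value of $i$, and we can choose $X_1\LL X_b$ in turn. So (1) holds.

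\medskip

If some pair between two of the sets $X_a$ is decided with colour $c$, then two intervals with these roots are as required. Suppose there is no such pair. Choose $x_a\in X_a$ for $1\le a\le b$,
uniformly and independently. By \ref{undecided}, each pair $\{x_a,x_{a'}\}$ is undecided with probability at most $2mA^2/w=2/b^2$. There are fewer than $b^2/2$ such pairs, and so for some choice
they are all decided, contrary to \ref{clique}. That completes the proof of \ref{base}.~\bbox

\noindent{\bf Proof of \ref{chi}.}\ \
Let $q=2$, $m=\lfloor(\log k)/7\rfloor$ and $A=\lfloor n^{1/10}\rfloor$. Then $m\ge 1$ and $A\ge k^5\ge 2^{35m}$, so \ref{base} applies.
The vertices of $M$ are the quadruples $(a,i,a',i')$ with $a,a'\in\{1\LL 2^{7m}\}$ distinct and $i,i'\in\{1\LL A^4\}$, ordered lexicographically; and $(a,i,a',i')$ is adjacent to $(a',i',a,i)$.
There are at most $k^2A^8\le n$ vertices. Those with a given first coordinate form a stable interval, so the interval chromatic number is at most $2^{7m}\le k$.

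The vertices beginning with $(a,i)$ form an interval $I_{a,i}$, and $M$ has an edge between $I_{a,i}$ and $I_{a',i'}$ whenever $a\ne a'$. Suppose that the colouring of \ref{base} has a copy of $M$ in one colour.
The images of the sets $I_{a,i}$ span disjoint intervals, and if we classify them by $a$ we contradict \ref{base}, with $c$ the other colour. Thus $r(M;2)>A^m$. Since $A\ge n^{1/11}$ and
$m\ge (\log k)/14$, we obtain \ref{chi}.~\bbox

\section{More colours}\label{sec:more}

When $q=2$, \ref{base} already gives the lower bound in \ref{minors}. For larger $q$ we use it in a different way: the colour that it assigns to a pair is regarded as forbidden for that pair.
We can afford to forbid $q-1$ colours on each pair, and each further one lets us take a lexicographic power.

Fix $q\ge 2$. A {\em $j$-system} is a list $(G_1\LL G_q)$ of ordered graphs on a common ordered vertex set, such that every two vertices are nonadjacent in at most $j$ of the graphs.
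Its {\em height} is the largest of $\mu(G_1)\LL \mu(G_q)$.

\begin{thm}\label{power}
Suppose there is a $j$-system with $N\ge 2$ vertices and height $h$, and let $z=\lceil 4q\log N\rceil$. Then for every integer $p\ge 1$, there is a $(j+1)$-system with $N^p$ vertices and height at most $4hz^p$.
\end{thm}
\Proof
Let the $j$-system be $(G_1\LL G_q)$, with vertex set $V$. There is a $q$-colouring $g$ of the pairs from $V$ such that every set of $z$ vertices includes a pair of each colour. Indeed, a uniformly random colouring
fails with probability at most
$$q\binom Nz(1-1/q)^{z(z-1)/2}\le \frac{q}{z!}\left(Ne^{-(z-1)/(2q)}\right)^z<1.$$
The new vertices are the words of length $p$ over the alphabet $V$. If two of them first differ in a position where their letters are $x$ and $y$, make them adjacent in $G_c'$ if and only if
$xy\in E(G_c)$ and $g(xy)\ne c$. Then $(G_1'\LL G_q')$ is a $(j+1)$-system. Fix $c$, and let $\mathcal I$ be a set of disjoint intervals with an edge of $G'_c$ between every two of them.

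\step{1}{For $0\le i\le p$, the members of $\mathcal I$ have at most $z^i$ different roots of length $i$.}

\noindent
Suppose that two of these roots first differ in a position where their letters are $x$ and $y$. Since there is an edge between the corresponding intervals, $g(xy)\ne c$.
So among the roots of length $i$ with any given proper prefix, fewer than $z$ letters occur in the next position, and (1) follows.

\step{2}{No word is the root of more than $2h$ members of $\mathcal I$.}

\noindent
Let $I_1<\cdots<I_t$ be members of $\mathcal I$ with root $u$. If $|u|=p$ then $t\le 1$, so let $|u|<p$. Let $P_a$ be the set of letters that immediately follow the prefix $u$ in members of $I_a$.
Then $|P_a|\ge 2$ and $\max P_a\le \min P_{a+1}$, and therefore $P_1<P_3<P_5<\cdots$ is a blockade in $V$. For distinct odd $a,a'$, the ends of an edge of $G'_c$ between $I_a$ and $I_{a'}$ first differ
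in position $|u|+1$, and so $G_c$ has an edge between $P_a$ and $P_{a'}$. Hence $\lceil t/2\rceil\le h$, and (2) follows.

\medskip

By (1) and (2), $|\mathcal I|\le 2h(1+z+\cdots+z^p)\le 4hz^p$, as \ref{power} requires.~\bbox

Now we can prove one half of \ref{minors}.

\begin{thm}\label{lower}
For each fixed $q\ge 2$, $\log R_q(s)=\Omega(f_q(s))$.
\end{thm}
\Proof
Let $s$ be large, and define
$$m=\left\lfloor \frac{\log s}{127+q^2}\right\rfloor,\qquad A=2^{30m},\qquad p=\left\lfloor \frac m{\log m}\right\rfloor,\qquad N_j=2^{30m^2p^{j-1}}.$$
Take the colouring of \ref{base}, and let $G_c$ consist of the edges whose colour is not $c$. This is a $1$-system with $N_1$ vertices and height less than $2^{7m}A^4=2^{127m}$.

Apply \ref{power} for $j=1\LL q-2$ in turn. At each step $z=\lceil 4q\log N_j\rceil\le m^q$, and so the height is multiplied by at most $4m^{qp}\le 2^{(q+1)m}$.
We obtain a $(q-1)$-system with $N_{q-1}$ vertices and height less than $2^{(127+q^2)m}\le s$. Every two of its vertices are adjacent in at least one of its graphs; colour each pair with the index of such a graph.
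This colouring shows that $R_q(s)>N_{q-1}$, and $\log N_{q-1}=30m^2p^{q-2}=\Omega(f_q(s))$. Thus \ref{lower} holds.~\bbox

\section{Finding pure blockades}\label{sec:upper}

Suppose that the edges of an ordered complete graph are coloured $1\LL q$. We call two disjoint sets of vertices {\em $j$-pure} if no edge between them has a colour in $\{1\LL j\}$.
The upper bound of \ref{known} eliminates the colours one by one, doubling the number of blocks at each step. We gain by multiplying the number of blocks by about $\sqrt{\log s}$ instead.
To do so we combine two classical arguments: passing to a large neighbourhood, as in Erd\H{o}s and Szemer\'edi~\cite{es}, and recursing inside the blocks of a pure blockade, as in Erd\H{o}s and Hajnal~\cite{eh}.

\begin{thm}\label{pure}
Let $s,t,h$ be positive integers, where $s,t\ge 2$, $t$ is a power of two, and $t^h\ge s$. Define $L_1=s^{\log t}$ and $L_{j+1}=(t^hL_j)^{t+h}$ for $j\ge 1$.
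Let the edges of an ordered complete graph be $q$-coloured so that each colour forms a graph $G$ with $\mu(G)<s$. Then for $1\le j\le q$, every blockade of length at least $L_j$ has
$t$ blocks that are pairwise $j$-pure.
\end{thm}
\Proof
We use induction on $j$. The case $j=1$ follows from:

\step{1}{For every integer $a\ge 0$, every blockade of length $s^a$ has $2^a$ blocks that are pairwise $1$-pure.}

\noindent
This is trivial for $a=0$. For $a\ge 1$, divide the blocks into $s$ consecutive groups of size $s^{a-1}$. The unions of the groups form a blockade of length $s$, and so two of them have no edge of colour $1$
between them. Applying induction on $a$ within these two groups gives (1).

\medskip

Now suppose that the theorem holds for some $j<q$, and let $L=t^hL_j$. Call two blocks {\em linked} if they are $j$-pure and not $(j+1)$-pure. There is an edge of colour $j+1$ between any two linked blocks.

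\step{2}{For all integers $a\ge 0$ and $0\le e\le h$, every blockade of length at least $L^{a+e}$ has either $a+1$ blocks that are pairwise $(j+1)$-pure, or $t^e$ blocks that are pairwise linked.}

\noindent
We argue by induction on $a+e$. If $a=0$ or $e=0$, one block suffices; so let $a,e\ge 1$, and put $Q=L^{a+e-1}$. Suppose first that some block $B$ is $(j+1)$-pure with at least $Q$ others.
Apply the case $(a-1,e)$ to those others. We obtain either $t^e$ pairwise linked blocks, or $a$ pairwise $(j+1)$-pure blocks to which $B$ can be added.

So we may assume that each block is $(j+1)$-pure with fewer than $Q$ others, and also that the first outcome of (2) fails. Take $L_j$ consecutive groups, each of $t^hQ$ blocks. Their unions form a blockade of length $L_j$,
and hence there are $t$ groups whose unions are pairwise $j$-pure. From each of these $t$ groups in turn, we select $t^{e-1}$ blocks as follows. Discard from the group every block that is $(j+1)$-pure with a block already selected.
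At most $t^h-1$ blocks have been selected so far, and so at least $Q$ blocks of the group remain. By the case $(a,e-1)$, some $t^{e-1}$ of them are pairwise linked, and we select these.
At the end we have $t^e$ pairwise linked blocks. So (2) holds.

\medskip

Take $a=t-1$ and $e=h$ in (2). The second outcome is impossible, because it would give $t^h\ge s$ blocks with an edge of colour $j+1$ between every two. Since $L^{t-1+h}\le L_{j+1}$, the theorem holds for $j+1$.
That completes the proof of \ref{pure}.~\bbox

The other half of \ref{minors} follows.

\begin{thm}\label{upper}
For each $q\ge 2$ and all sufficiently large $s$, $\log R_q(s)\le 9^{q-1}f_q(s)$.
\end{thm}
\Proof
Let $\ell=\log s$, let $t$ be the power of two with $\sqrt\ell\le t<2\sqrt\ell$, and let $h=\lceil \ell/\log t\rceil$. No two nonempty sets are $q$-pure. Hence \ref{pure}, applied to the blockade of singletons,
shows that $R_q(s)\le L_q$. For large $s$ we have $t+h\le 3\ell/\log \ell$, and $t^h\le ts\le L_j^2$ for each $j$. Therefore $\log L_{j+1}\le (9\ell/\log \ell)\log L_j$. Since $\log L_1\le \ell\log \ell$,
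we deduce \ref{upper}.~\bbox

Together, \ref{lower} and \ref{upper} give \ref{minors}, and hence \ref{main}.

\section{Degenerate graphs}\label{sec:degen}

If the graph to be found is not a matching, its absence yields only a sparse pair, rather than an anticomplete one. This is the content of the greedy embedding lemma of Graham, R\"odl and
Ruci\'nski~\cite{grr}, which was used for ordered graphs in~\cite{cfls}. We include a proof of the version we need.

\begin{thm}\label{greedy}
Let $H$ be a $d$-degenerate ordered graph with $n$ vertices, let $0<\eta\le 1$, and let $(B_1\LL B_n)$ be a blockade in an ordered graph $G$ that has no copy of $H$.
Then there exist distinct $u,v$, and $X\subseteq B_u$ and $Y\subseteq B_v$, with $|X|/|B_u|,\,|Y|/|B_v|\ge \eta^d/n$, such that $G$ has fewer than $\eta|X||Y|$ edges between $X$ and $Y$.
\end{thm}
\Proof
Suppose there are no such sets, and let $V(H)=\{1\LL n\}$. We embed the vertices one at a time, each $u$ into $B_u$, in a sequence in which every vertex has at most $d$ earlier neighbours.
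For each vertex $v$ not yet embedded, let $C_v$ be the set of vertices in $B_v$ that are adjacent to the images of all embedded neighbours of $v$. We maintain that $|C_v|\ge \eta^{e}|B_v|$, where $e\le d$ is the number of those neighbours.

Let $u$ be the next vertex. For each neighbour $v$ of $u$ not yet embedded, let $X_v$ be the set of vertices in $C_u$ with fewer than $\eta|C_v|$ neighbours in $C_v$. Then $|X_v|<|C_u|/n$, since otherwise we could take
$X=X_v$ and $Y=C_v$. So some vertex of $C_u$ is in none of the sets $X_v$, and we embed $u$ there. Eventually this produces a copy of $H$, a contradiction. So \ref{greedy} holds.~\bbox

To prove \ref{degen}, we carry sparse pairs from one colour to the next, rather than sparse sets. The advantage is that only polynomially small densities are ever needed.
Step (1) below is a standard argument; see for instance Fox and Sudakov~\cite{fs}.

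\bigskip
\noindent{\bf Proof of \ref{degen}.}\ \
Take a $q$-colouring of the edges of the ordered graph $K_N$ with no monochromatic copy of $H$. For disjoint nonempty sets $X,Y$ and $0\le j\le q$, let $\rho_j(X,Y)$ be the proportion of the edges between $X$ and $Y$
with a colour in $\{1\LL j\}$. If $L\ge 1$ is an integer and $\varepsilon>0$, call $(L,\varepsilon)$ {\em $j$-good} if for every integer $w\ge 1$, every set of at least $Lw$ vertices includes sets $X<Y$ with
$|X|,|Y|\ge w$ and $\rho_j(X,Y)\le \varepsilon$.

\step{1}{Let $(L,\varepsilon)$ be $j$-good, and let $a\ge 0$ and $w\ge 1$ be integers. Then every set of at least $(2L)^aw$ vertices includes a blockade of length $2^a$ and width at least $w$,
such that $\rho_j(B,B')\le 2^{a+1}\varepsilon$ for every two of its blocks $B,B'$.}

\noindent
We use induction on $a$, the case $a=0$ being trivial. Choose $X<Y$, both of size at least $2(2L)^{a-1}w$, with $\rho_j(X,Y)\le \varepsilon$. At least half of the vertices $x\in X$ satisfy
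$\rho_j(\{x\},Y)\le 2\varepsilon$. Apply the inductive hypothesis to these vertices, obtaining $2^{a-1}$ blocks. Each such block $B$ satisfies $\rho_j(B,Y)\le 2\varepsilon$, and so at most $2^{-a}|Y|$ vertices $y\in Y$ have
$\rho_j(B,\{y\})>2^{a+1}\varepsilon$. Delete these vertices from $Y$, for every $B$. At least half of $Y$ remains, and the inductive hypothesis provides the other $2^{a-1}$ blocks inside it. So (1) holds.

\step{2}{Let $j<q$ and $0<\eta\le 1$, and put $a=\lceil\log n\rceil$ and $\varepsilon=\eta^{2d+1}/(4n^3)$. If $(L,\varepsilon)$ is $j$-good, then $((2L)^a\lceil n\eta^{-d}\rceil,2\eta)$ is $(j+1)$-good.}

\noindent
By (1), every set of at least $(2L)^a\lceil n\eta^{-d}\rceil w$ vertices includes a blockade of length $n$ and width at least $n\eta^{-d}w$, with $\rho_j(B,B')\le 4n\varepsilon$ for every two blocks.
Apply \ref{greedy} to the graph formed by colour $j+1$. The resulting sets $X,Y$ have size at least $w$, one of them precedes the other, and
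$$\rho_{j+1}(X,Y)\le \eta+4n\varepsilon(n\eta^{-d})^2=2\eta.$$
So (2) holds.

\medskip

Let $\varepsilon_q=1/2$, and let $\varepsilon_j=(\varepsilon_{j+1}/2)^{2d+1}/(4n^3)$ for $j=q-1\LL 0$. Then $\log(1/\varepsilon_j)=O(\log n)$ for all $j$, where implied constants depend only on $d$ and $q$.
Trivially $(2,\varepsilon_0)$ is $0$-good. By (2), there are integers $L_0=2,L_1\LL L_q$ such that $(L_j,\varepsilon_j)$ is $j$-good for each $j$, and
$$\log L_{j+1}\le \lceil\log n\rceil(1+\log L_j)+O(\log n).$$
It follows that $\log L_q=O((\log n)^q)$. But $\rho_q(X,Y)=1$ for all $X,Y$, and so $N<L_q$. That completes the proof of \ref{degen}.~\bbox

We do not know whether the bound in \ref{degen} can be improved to $O(f_q(n))$ when $q\ge 3$.

\section{Edge-coloured tournaments}\label{sec:tour}

As in~\cite{pure10}, we move between tournaments and ordered graphs by numbering the vertices and recording the {\em backedges}, the edges directed from a later vertex to an earlier one.
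The two reductions below are of the kind used in~\cite{fhw}; the improvement comes from \ref{main} and \ref{degen}.

\bigskip
\noindent{\bf Proof of \ref{tour}.}\ \
For the first statement, order $V(D)$ so that there are no backedges. Let $H_1$ be the underlying graph of $D$ with this order, and let $H_2$ be the same graph with the reverse order.
Let $H$ be an ordered graph that is the disjoint union of $H_1$ and $H_2$; it is $d$-degenerate and has $2n$ vertices. Take a tournament with $r(H;2q)$ vertices and $q$-coloured edges. Number its vertices arbitrarily, and split
each colour into two, according to whether or not the edge is a backedge. There is a copy of $H$ in one of these $2q$ colours. If it consists of backedges, its copy of $H_2$ is a monochromatic $D$, and otherwise its copy of $H_1$ is.
Thus $\vec r(D;q)\le r(H;2q)$, and the first statement follows from \ref{degen}.

For the second, by \ref{main} there is an ordered matching $M$ with vertex set $\{1\LL n\}$ such that $\log r(M;q)\ge cf_q(n)$. Join $i$ to $i+1$ for $1\le i<n$, where they are not already adjacent, and direct every edge from its
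smaller end to its larger end. This gives an acyclic digraph $D$ with maximum degree at most three. Since $1\LL n$ are the vertices of a directed path of $D$, in that order, every embedding of $D$ in a transitive tournament preserves the order.
Hence $\vec r(D;q)\ge r(M;q)$, and the proof of \ref{tour} is complete.~\bbox

We have not determined the correct power of $\log n$ in \ref{tour}, beyond showing that it lies between $q$ and $2q$.

\end{document}
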